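\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Res}{Res}

\title{Uniqueness of the $E_8$ Teichm\"{u}ller curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the unfolding of the $(3,5,7)$ triangle generates the only algebraically primitive Teichm\"{u}ller curve in the even component of $\Omega\mathcal{M}_4(6)$. More generally, it is the only algebraically primitive Teichm\"{u}ller curve in a minimal stratum of genus at least $4$ along which the zero is a total ramification point of a degree $3$ map to the sphere.
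\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

A holomorphic $1$-form $\om$ on a closed Riemann surface $X$ of genus $g$ determines a translation surface, and $\GL^+(2,\R)$ acts on the space $\Om\cM_g$ of such pairs by affine deformation. If the stabilizer of $(X,\om)$ is a lattice in $\SL(2,\R)$, then the image of the orbit in $\cM_g$ is an algebraic curve, called a {\em Teichm\"{u}ller curve}. The trace field of the lattice is totally real of degree at most $g$, and the curve is {\em algebraically primitive} when this degree equals $g$.

In genus $2$ there are infinitely many algebraically primitive Teichm\"{u}ller curves, and all of them are known \cite{McM:spin}, \cite{McM:torsion}. Each higher genus contains only finitely many \cite{EFW}, and the problem is to find them. Lee has recently done this for the hyperelliptic components of $\Om\cM_g(g-1,g-1)$ with $g \geq 3$ and of $\Om\cM_g(2g-2)$ with $g \geq 5$, where the only examples come from regular polygons \cite{Lee:two}, \cite{Lee:min}.

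Two algebraically primitive examples are known that are not hyperelliptic. They arise from billiards in the triangles with angles proportional to $(2,3,4)$ and $(3,5,7)$ \cite{KS}, \cite{Vor}, and also from Thurston's construction applied to the Dynkin diagrams $E_7$ and $E_8$ \cite{Lei}. We call the second one the {\em $E_8$ curve}. It is generated by the form $dx/y^2$ on $y^3 = x^5 + 1$, has trace field $\Q(\cos(\pi/15))$, and lies in the nonhyperelliptic even component $\Om\cM_4(6)^{\rm even}$. We prove that it is the only example in this component.

\begin{thm} \label{thm:E8}
The $E_8$ curve is the unique algebraically primitive Teichm\"{u}ller curve in $\Om\cM_4(6)^{\rm even}$.
\end{thm}

Say that a Teichm\"{u}ller curve in a nonhyperelliptic component of $\Om\cM_g(2g-2)$ is {\em trigonal at its zero} if $h^0(X,3Z) = 2$ for all of its members, where $Z$ is the zero of $\om$. In $\Om\cM_4(6)^{\rm even}$ this is automatic, since $3Z$ is an effective even theta characteristic. Our second result shows that the $E_8$ curve has no analogue in higher genus.

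\begin{thm} \label{thm:higher}
For $g \geq 5$, no algebraically primitive Teichm\"{u}ller curve in $\Om\cM_g(2g-2)$ is trigonal at its zero.
\end{thm}

In strata with several zeros, the main tool has been M\"{o}ller's theorem that the difference of two zeros is torsion \cite{Mol:torsion}, applied at the cusps as in \cite{McM:torsion}, \cite{Mol:finiteness}, \cite{BM}. This says nothing when there is only one zero. However, M\"{o}ller proves that {\em every} section of the family of Jacobians is torsion, and real multiplication supplies other sections: each endomorphism defines a line bundle on the Jacobian, which can be restricted to the curve. In Section \ref{sec:cusps}, we compute these sections near a cusp and obtain a torsion condition for minimal strata.

We use this condition to first order in the smoothing parameter of the cusp, together with the fact that the eigenforms vanish to fixed orders at $Z$. In Section \ref{sec:trig}, we parametrize the cusps, and we prove Theorem \ref{thm:higher} by a positivity argument. In Section \ref{sec:main}, we solve the first-order equations in genus $4$. They force all cylinders in a periodic direction to have the same modulus, and then they leave exactly two stable forms, which are the two cusps of the $E_8$ curve. No computer search is needed. \\

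\paragraph{\bf Notes and references.} The filtration of the Hodge bundle by vanishing orders is due to Yu and Zuo \cite{YZ}, following the work of Chen and M\"{o}ller on non-varying strata \cite{CM}. Bainbridge, Habegger, and M\"{o}ller used it to locate the zeros of the eigenforms \cite{BHM}, and it is also central to \cite{Lee:min}. Lemma \ref{lem:orders} is a case of their argument. The sections attached to endomorphisms are known in number theory as Chow--Heegner points \cite{DRS}, \cite{DL}. The first variation of a $1$-form under plumbing goes back to \cite{Fay} and \cite{Yam}. For earlier finiteness results in minimal strata, see \cite{MW} and \cite{BHM}.

\section{Cusps in the minimal stratum} \label{sec:cusps}

We begin by recalling the structure of an algebraically primitive Teichm\"{u}ller curve near a cusp. We then derive the torsion condition and compute its first variation.

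Fix an algebraically primitive Teichm\"{u}ller curve in $\Om\cM_g(2g-2)$ with trace field $K$. A suitable finite unramified cover has a compactification $\mathcal{C}$ carrying a family of stable curves $\pi : \mathcal{X} \to \mathcal{C}$. The zero defines a section $Z$ that avoids the nodes.

\begin{thm} (\cite{Mol:RM}, \cite{Mol:torsion}) \label{thm:Mol}
Over the smooth locus of $\pi$, the following hold.
\begin{enumerate}
\item The family of Jacobians has real multiplication by $K$. The eigenspaces $\LL_1,\dots,\LL_g$ of $K$ in $R^1\pi_*\R$ are symplectically orthogonal variations of Hodge structure of rank $2$, and $\LL_1$ is spanned by the real and imaginary parts of $\om$.
\item The group of algebraic sections of the family of Jacobians is finite.
\end{enumerate}
\end{thm}

In particular, the Hodge bundle on $\mathcal{C}$ is a direct sum of line bundles $L_1 \oplus \dots \oplus L_g$.

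A cusp corresponds to a direction in which the surface decomposes into cylinders with commensurable moduli \cite{Vee}. The logarithm of the monodromy around the cusp is nonzero and commutes with $K$, so it has rank $1$ on every $\LL_i$. Hence there are exactly $g$ cylinders. Denote their core curves by $a_1,\dots,a_g$. The stable fiber is $\mathbb{P}^1$ with $g$ pairs of points $x_j,y_j$ identified. Placing $Z$ at $\infty$, the limit of $\om$ is, up to scale,
\[
\om_1 = \frac{dz}{\Pi(z)} = \sum_{j=1}^g c_j \left(\frac{dz}{z-x_j} - \frac{dz}{z-y_j}\right), \qquad \Pi(z) = \prod_{j=1}^g (z-x_j)(z-y_j) .
\]
Let $V$ be the space of polynomials $F$ of degree at most $2g-2$ with $F(x_j) = F(y_j)$ for all $j$, and write $F_j$ for this common value. The stable forms are the forms $F\om_1$ with $F \in V$. We set
\[
\delta_j = x_j - y_j, \qquad \lambda_j = c_j\delta_j .
\]

Choose coordinates $u_j$ at $x_j$ and $v_j$ at $y_j$ with $\om_1 = c_j\,du_j/u_j = -c_j\,dv_j/v_j$. Gluing by $u_jv_j = q_j$ gives a family of curves depending on $\mathbf{q} = (q_1,\dots,q_g)$. This operation just truncates the infinite cylinders of $\om_1$ and reglues them. Thus, near the cusp, the Teichm\"{u}ller curve is given by
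\begin{equation} \label{eq:germ}
q_j = \varepsilon_j q^{m_j}, \qquad j = 1,\dots,g,
\end{equation}
where $\varepsilon_j \neq 0$ and the positive integers $m_j$ are proportional to the moduli of the cylinders.

A stable form $\eta$ with residue $r_j$ at $x_j$ extends uniquely to a holomorphic family of forms with $a_j$-periods $2\pi i r_j$, and we always use this extension. The $a$-periods of the classes in $\LL_i$ span a line, generated by a real vector $r^i$. The corresponding forms $\om_i$ are eigenforms along (\ref{eq:germ}). Since the multitwist around the cusp preserves each $\LL_i$, we have
\begin{equation} \label{eq:orth}
\sum_j m_j r^i_j r^k_j = 0, \qquad i \neq k .
\end{equation}
The part of $\LL_i$ with vanishing $a$-periods is a line, on which the monodromy is trivial. It follows that every period of $\om_i$ along (\ref{eq:germ}) is an affine function of a single function $T_i(q) = \log q + O(1)$. In particular, {\em a period of $\om_i$ that stays bounded as $q \to 0$ is constant}.

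Cutting along the curves $a_j$ gives a planar surface $X^\circ$. Fix paths in $X^\circ$ from $Z$ to the boundary circles. On the $j$th cylinder, write
\[
\eta = \Big(h_0 + \sum_{n \geq 1} (h_n u_j^n + h_{-n} v_j^n)\Big)\om_1 .
\]
On the two sides of $a_j$, the primitive $\int_Z \eta$ has the expansions
\begin{align*}
\Phi^+ &= r_j \log u_j + \phi_j^+ + c_j\sum_{n \geq 1} \frac{h_n u_j^n - h_{-n}v_j^n}{n}, \\
\Phi^- &= -r_j \log v_j + \phi_j^- + c_j\sum_{n \geq 1} \frac{h_n u_j^n - h_{-n}v_j^n}{n} .
\end{align*}
Let $\phi_j = (\phi_j^+ + \phi_j^-)/2$. For a second form $\eta'$, define
\begin{equation} \label{eq:pair}
\langle \eta,\eta' \rangle_j = r_j'\phi_j - r_j\phi_j' + c_j^2 \sum_{n \geq 1} \frac{q_j^n}{n}\,(h_n h_{-n}' - h_{-n}h_n') .
\end{equation}
This pairing is skew-symmetric, and it is holomorphic in $\mathbf{q}$ near $0$.

\begin{thm} \label{thm:torsion}
For every stable form $\eta$ and every $k$, the function
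\[
\Theta_k(\eta) = \sum_j m_j r^k_j \langle \eta, \om_k \rangle_j
\]
is constant along (\ref{eq:germ}).
\end{thm}

\begin{proof}
We may scale each $\om_k$ to have residues $r^k$. Let $\eta_1,\dots,\eta_g$ be the forms whose residue vectors are the standard basis. The functions $\exp\int_Z \eta_j$ lift the Abel--Jacobi map to a map $X^\circ \to (\C^*)^g$.

Let $\alpha \in K$ be an endomorphism of the family of Jacobians. Pull back the Poincar\'{e} bundle by $(1,\alpha)$, and then by the Abel--Jacobi map. Twisting by a multiple of $Z$ gives a line bundle of degree $0$ on each fiber, and hence an algebraic section $s_\alpha$ of the family of Jacobians.

Since $\alpha$ is symmetric, the automorphy factor of the Poincar\'{e} bundle describes a meromorphic section of the pullback as a meromorphic function $s$ on $X^\circ$ whose boundary values along $a_j$ satisfy
\[
s^+/s^- = \exp(-\Psi_j^+ - \Psi_j^-), \qquad \Psi_j = \int_Z \alpha^*\eta_j .
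\]
(For $\alpha = 1$, this is the transformation law of the square of the theta function.) We may assume that $s$ has no zeros or poles on the curves $a_j$.

We now follow Riemann's computation of the divisor of a theta function. For two series $\Phi = r\log u + \sum \Phi_n u^n$ and $\Phi' = r'\log u + \sum \Phi'_n u^n$, with $n$ ranging over $\Z$, let
\[
\{\Phi,\Phi'\} = r'\Phi_0 - r\Phi_0' + \sum_n n\Phi_{-n}\Phi_n' .
\]
Suppose that $\eta$ has integer residues, and let $\Phi = \int_Z \eta$. The residue theorem for $\Phi\, d\log s$ on $X^\circ$, slit along arcs joining its boundary circles, gives
\[
\sum_{x \in {\rm div}(s)} \Phi(x) \equiv -\sum_j \big(\{\Phi^+,\log s^+\} - \{\Phi^-,\log s^-\}\big) \pmod{\pi i \Z},
\]
where the $j$th term is computed in the coordinate $u_j$. The difference $\Phi^+ - \Phi^-$ is a period of $\eta$, and the winding numbers of $s^\pm$ are integers. Modulo half-periods, we may therefore replace both $\Phi^+$ and $\Phi^-$ by their mean. The bracket of the means of two primitives is (\ref{eq:pair}), since the terms in $\log q_j$ cancel. Thus, up to $2$-torsion, $s_\alpha$ is represented by the functional
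\[
\eta \mapsto 2\sum_j \langle \eta,\alpha^*\eta_j \rangle_j = 2\sum_k \frac{\alpha_k}{n_k}\,\Theta_k(\eta) .
\]
Here $\alpha_k$ is the eigenvalue of $\alpha$ on $\LL_k$ and $n_k = \sum_j m_j (r_j^k)^2$, and we have used (\ref{eq:orth}) to write $\eta_j = \sum_k m_j r_j^k \om_k / n_k$.

By Theorem \ref{thm:Mol}, $s_\alpha$ is torsion. So the value of this functional on $\om_i$ is the period of $\om_i$ along a locally constant rational cycle. It is bounded, and therefore constant. The vectors $(\alpha_k)$ span $\R^g$, so each $\Theta_k(\om_i)$ is constant.
\end{proof}

Call an element $m$ of $\{m_1,\dots,m_g\}$ {\em indecomposable} if it is not a sum of two or more elements of this set, with repetitions allowed. For instance, the smallest element is indecomposable. Fix such an $m$, and let a dot denote the derivative $\sum_{m_j = m} \varepsilon_j \partial/\partial q_j$ at $\mathbf{q} = 0$. This derivative is the coefficient of $q^m$ along (\ref{eq:germ}), so it annihilates every holomorphic function that is constant along (\ref{eq:germ}). Let
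\[
\kappa_j = \dot q_j \,\frac{dz}{du_j}(x_j)\,\frac{dz}{dv_j}(y_j),
\]
so that $\kappa_j \neq 0$ exactly when $m_j = m$.

For $\eta = F\om_1$, the form $\dot\eta$ on $\mathbb{P}^1$ has no residues, and its polar parts are found by substituting $v_j = q_j/u_j$ in the expansion of $\eta$. This gives $\dot\eta = d\rho_F$, where
\begin{equation} \label{eq:rho}
\rho_F(z) = \sum_j \kappa_j c_j \left(\frac{F'(x_j)}{z - y_j} - \frac{F'(y_j)}{z-x_j}\right) .
\end{equation}
The derivatives of $\phi_j^\pm$ are the constant terms of $\rho_F$ in the coordinates $u_j$ and $v_j$. Hence $\dot\phi_j$ equals
\begin{equation} \label{eq:mean}
\ol\rho_F(j) = \frac{1}{2c_j}\big(\Res_{x_j} \rho_F\om_1 - \Res_{y_j}\rho_F\om_1\big) .
\end{equation}
For polynomials $F$ and $G$, let
\[
\beta(F,G) = \sum_j \kappa_j c_j^2 \big(F'(x_j)G'(y_j) + F'(y_j)G'(x_j)\big) .
\]
For $F \in V$, let $F^*$ be the element of $V$ with values $F_j^* = (x_j+y_j)F_j/2$. Define a skew-symmetric form on $V$ by
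\begin{equation} \label{eq:skew}
\begin{split}
\Lambda(F,G) = {}& \sum_j \kappa_jc_j^2\Big(G_j\big(F'(x_j)+F'(y_j)\big) - F_j\big(G'(x_j)+G'(y_j)\big)\Big) \\
& - \beta(F,G^*) + \beta(F^*,G) .
\end{split}
\end{equation}

\begin{lem} \label{lem:first}
The following hold.
\begin{enumerate}
\item For all $F \in V$, we have $\sum_j m_jc_j^2\,\ol\rho_F(j) = 0$.
\item If $\om_k = G\om_1$ is an eigenform with $(m_jr_j^k)$ proportional to $(\delta_j)$, then $\Lambda(F,G) = 0$ for all $F \in V$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\om_1$, the numbers $\phi_j$ are constant and $h_n = 0$ for $n \neq 0$. So (1) is the vanishing of the derivative of $\Theta_1(F\om_1)$.

In (2), the derivative of $\Theta_k(F\om_1)$ is a nonzero multiple of
\begin{equation} \label{eq:dTheta}
\sum_j \lambda_j\big(G_j\ol\rho_F(j) - F_j\ol\rho_G(j)\big) + \sum_j \kappa_jc_j^2\delta_j\big(F'(x_j)G'(y_j) - F'(y_j)G'(x_j)\big) .
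\end{equation}
The polynomial $H = zG - G^*$ has degree at most $2g-1$, and $H(x_j) = -H(y_j) = \delta_jG_j/2$. The form $H\rho_F\om_1$ is regular at $\infty$, so the residue theorem gives
\[
\sum_j \lambda_jG_j\ol\rho_F(j) = \beta(F,zG) - \beta(F,G^*) .
\]
The same holds with $F$ and $G$ exchanged. By the product rule, $\beta(F,zG) - \beta(G,zF)$ is the first line of (\ref{eq:skew}) minus the second sum in (\ref{eq:dTheta}). Thus, (\ref{eq:dTheta}) equals $\Lambda(F,G)$.
\end{proof}

\section{Trigonal cusps} \label{sec:trig}

From now on, we assume that $g \geq 4$ and that the Teichm\"{u}ller curve is trigonal at its zero. In this section, we determine the vanishing orders of the eigenforms, put the cusps in a normal form, and prove Theorem \ref{thm:higher}.

\begin{lem} \label{lem:orders}
On every fiber of $\pi$, including the stable fibers, the Weierstrass semigroup of $Z$ is generated by $3$ and $g+1$, and the $g$ eigenforms have distinct vanishing orders at $Z$ that do not depend on the fiber. In particular, $g \neq 5$.
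\end{lem}

\begin{proof}
Every fiber is irreducible with canonical divisor $(2g-2)Z$, so the semigroup of $Z$ is symmetric with $g$ gaps. By semicontinuity, it contains $2$ or $3$. It cannot contain $2$ on a smooth fiber, since the hyperelliptic surfaces form a component of the stratum \cite{KZ}. If it contained $2$ at a cusp, then the resulting involution would negate $\om_1$ and exchange $x_j$ with $y_j$. After rescaling $v_j$, it would exchange $u_j$ with $v_j$, so it would extend to the nearby smooth fibers, which is again impossible. A symmetric semigroup with $g$ gaps and smallest positive element $3$ is generated by $3$ and $g+1$. In particular, $3 \nmid g+1$.

The vanishing sequence $k_1 > \dots > k_g$ of the $1$-forms at $Z$ is therefore the same on all fibers. Let $N$ be the restriction of the relative dualizing sheaf to $Z$, which has positive degree. The Hodge bundle has a filtration with quotients $N^{k_i+1}$, so its degree is $\sum (k_i+1)\deg N$.

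Number the $L_i$ so that their generic vanishing orders $k_i'$ decrease. By linear independence, $k_i' \leq k_i$. The leading coefficient at $Z$ is a nonzero map $L_i \to N^{k_i'+1}$. Comparing total degrees, we see that $k_i' = k_i$ and that each of these maps is an isomorphism.
\end{proof}

Keep this numbering, and fix a cusp. The degrees of the nonzero elements of $V$ are the elements of the semigroup up to $2g-2$. The last two vanishing orders are $k_{g-1} = 1$ and $k_g = 0$.

After translating $z$, we may assume that $V$ contains
\[
f(z) = z^3 - 3pz .
\]
Let $t_j$ be the third point of the fiber of $f$ through $x_j$ and $y_j$. The values $f_j = f(t_j)$ are distinct, and
\begin{equation} \label{eq:nodes}
\begin{gathered}
(z-x_j)(z-y_j) = z^2 + t_jz + t_j^2 - 3p, \qquad \delta_j^2 = -3(t_j^2-4p), \\
f'(x_j) = \delta_j(x_j-t_j), \qquad f'(y_j) = -\delta_j(y_j-t_j) .
\end{gathered}
\end{equation}
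Let $W(t) = \prod_j (t-t_j)$. Write an element of $V$ of degree $g+1$ as $A(f) + B(f)z + C(f)z^2$. Then $B(f(t)) - tC(f(t))$ has degree $g$ and vanishes at every $t_j$, so after scaling,
\begin{equation} \label{eq:W}
W(t) = B(f(t)) - tC(f(t)) .
\end{equation}
The first formula in (\ref{eq:nodes}) is symmetric in $z$ and $t_j$. It follows that $\Pi(z)$ is the product of the values of $W$ at the other two points of the fiber of $f$ through $z$. That is,
\begin{equation} \label{eq:Pi}
\Pi = B(f)^2 + zB(f)C(f) + (z^2-3p)C(f)^2 .
\end{equation}
Since $\Pi$ has simple roots, $C(f_j) \neq 0$. Differentiating (\ref{eq:W}) and (\ref{eq:Pi}) gives
\begin{equation} \label{eq:lambda}
\lambda_j = \frac{\delta_j}{\Pi'(x_j)} = -\frac{1}{C(f_j)W'(t_j)} .
\end{equation}

\begin{lem} \label{lem:real}
The vector $(m_jr_j^g)$ is proportional to $(\delta_j)$. Each of the vectors $(c_j)$, $(\delta_j)$, $(\lambda_j)$, $(W'(t_j))$, $(C(f_j))$ is a complex multiple of a real vector.
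\end{lem}

\begin{proof}
A stable form with residues $r_j$ vanishes at $\infty$ if and only if $\sum r_j\delta_j = 0$, and it vanishes twice if and only if in addition $\sum r_j\delta_jt_j = 0$. By (\ref{eq:orth}), the vector $(\delta_j)$ is a multiple of $(m_jr_j^g)$, and $(\delta_jt_j)$ lies in the span of $(m_jr_j^g)$ and $(m_jr_j^{g-1})$. Hence the points $t_j$ lie on a real line in $\C$. Since $(c_j)$ is a multiple of $r^1$, the claims follow, using (\ref{eq:lambda}) for the last one.
\end{proof}

\begin{proof} (of Theorem \ref{thm:higher})
By Lemma \ref{lem:orders}, we have $g \geq 6$. Take $m$ to be the smallest $m_j$. The form $f\om_1$ is a combination of $\om_1$ and $\om_2$, so it vanishes to order at least $2g-5$ at $Z$ along (\ref{eq:germ}). Therefore $\rho_f$ vanishes to order at least $2g-4$ at $\infty$, and $v = \rho_f\Pi$ is a polynomial of degree at most $4$. By (\ref{eq:rho}),
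\[
v(x_j) = -\kappa_jf'(y_j), \qquad v(y_j) = -\kappa_jf'(x_j) .
\]
Since $f'$ cannot vanish at both $x_j$ and $y_j$, we have $v \neq 0$. Moreover, $vf'$ lies in $V$ and has degree at most $6 < g+1$. So $vf' = \gamma(f)$ for a nonzero polynomial $\gamma$ of degree at most $2$.

Let $F = P(f)$ with $\deg P \leq 3$. Then $F \in V$, and $\rho_F = P'(f)\rho_f$ because both sides have the same polar parts and vanish at $\infty$. We claim that
\begin{equation} \label{eq:third}
\ol\rho_F(j) = -\frac{P'(f_j)}{C(f_j)^2} \cdot \frac{v}{f'}(t_j) .
\end{equation}
Suppose first that $f'(t_j) \neq 0$. On the sheets of $f$ through $x_j,y_j,t_j$, write $\om_1 = \varphi_1\,df$, $\varphi_2\,df$, $\varphi_3\,df$. The form $\om_1$ is $W(z)\,dz$ times a function of $f$, and $dz$ and $z\,dz$ have trace zero under $f$. So (\ref{eq:W}) gives $\varphi_1 + \varphi_2 + \varphi_3 = 0$. On the $i$th sheet, $\rho_F = P'\gamma\varphi_i$. By (\ref{eq:mean}),
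\[
2c_j\ol\rho_F(j) = \Res_{f_j} P'\gamma\,(\varphi_1^2 - \varphi_2^2)\,df = -2c_j\,(P'\gamma\varphi_3)(f_j) = -2c_j\rho_F(t_j) .
\]
Since $\Pi(t_j) = C(f_j)^2f'(t_j)$, this is (\ref{eq:third}). If $f'(t_j) = 0$, then $p \neq 0$ because $\delta_j \neq 0$, and we will see next that $v/f'$ is then a polynomial. The computation above is local, and it applies to any germs $B,C$ with $B = tC$ at $f(t)$. So (\ref{eq:third}) follows in this case by letting $t \to t_j$.

Suppose that $p \neq 0$. Then $\gamma$ vanishes at both critical values of $f$, so $\gamma(f)$ is a multiple of $f^2 - 4p^3 = (z^2-p)^2(z^2-4p)$. Thus, $v/f'$ is a nonzero multiple of $z^2-4p$. Lemma \ref{lem:first}(1) with $F = f$, together with (\ref{eq:nodes}), gives
\[
\sum_j m_j \frac{\lambda_j^2}{C(f_j)^2} = 0 .
\]
This contradicts Lemma \ref{lem:real}.

Suppose that $p = 0$. Then $\delta_j^2 = -3t_j^2$, so after scaling $z$, all of the $t_j$ are real and nonzero. Choose $P$ so that the coefficients of $P'$ are the complex conjugates of those of $\gamma$. We get
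\[
\sum_j m_j \frac{c_j^2\,|\gamma(f_j)|^2}{C(f_j)^2f'(t_j)^2} = 0 .
\]
By Lemma \ref{lem:real}, $\gamma$ vanishes at all $g$ of the values $f_j$, which is impossible.
\end{proof}

\section{Candidate stable forms in genus $4$} \label{sec:main}

In this section, we take $g = 4$. We turn the first-order conditions into polynomial equations in the $t_j$ and $m_j$, solve them, and complete the proof of Theorem \ref{thm:E8}.

Equation (\ref{eq:W}) now reads
\[
W(t) = (t-e)(f(t)-b) - d, \qquad C(f) = b - f,
\]
for some constants $e,b,d$. Let $\tau = t-e$. Since $d = \tau_j(f_j-b)$ and $f_j \neq b$ for all $j$, the numbers $d$ and $\tau_j$ are nonzero. At the roots of $W$, we have
\begin{equation} \label{eq:basic}
\lambda = \frac{\tau}{dW'}, \qquad \tau W' = \tau^2f' + d .
\end{equation}
Fix an indecomposable $m$, let $w_j = \kappa_j\lambda_j$, and write $[H] = \sum_j w_jH(t_j)$ for a function $H(t)$.

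For $F \in V$, define $\xi_F$ and $\zeta_F$ at each node by
\[
F'(x) = \frac{\delta}{d}\big(\xi_F(x-t) + \zeta_F\big), \qquad F'(y) = -\frac{\delta}{d}\big(\xi_F(y-t) + \zeta_F\big) .
\]
Let $E_n$ be the element of $V$ with values $\tau_j^n$. Using (\ref{eq:nodes}) and the expansion of $W$ in powers of $\tau$, we find that $E_0 = 1$ and
\begin{align*}
E_{-1} &= (f-b)/d, & E_1 &= -(z^2+ez+e^2-3p)E_{-1} - z - 2e, \\
E_{-2} &= E_{-1}^2, & E_2 &= -3eE_1 - 3(e^2-p) - (f(e)-b)E_{-1} + dE_{-2} .
\end{align*}
Differentiating gives the following values.
\begin{equation} \label{eq:data}
\begin{array}{c|ccccc}
 & E_2 & E_1 & E_0 & E_{-1} & E_{-2} \\ \hline
\xi & W' - 2\tau^3 & -\tau^2 & 0 & 1 & 2/\tau \\
\zeta & 3eW' & -W' & 0 & 0 & 0
\end{array}
\end{equation}

\begin{lem} \label{lem:moments}
The stable form determines $(w_j)$ up to scale. After scaling,
\begin{equation} \label{eq:moments}
[1] = 1, \qquad [t] = 0, \qquad [t^2] = 2p, \qquad [t^3] = \mu,
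\end{equation}
where $\mu = \frac{2}{5}(b-3pe)$. Moreover, every $m_j$ is a multiple of the smallest one.
\end{lem}

\begin{proof}
By Lemma \ref{lem:orders}, along (\ref{eq:germ}) the form $f\om_1$ vanishes to order at least $3$ at $Z$, and $E_1\om_1$ vanishes at $Z$. So $\rho_f = O(z^{-4})$ and $\rho_{E_1} = O(z^{-2})$. By (\ref{eq:rho}) and (\ref{eq:nodes}),
\[
\rho_f = -3\sum_j w_j\,\frac{t_jz+2p}{z^2+t_jz+t_j^2-3p} .
\]
The coefficients of $z^{-1}$ and $z^{-2}$ give $[t] = [t^2-2p] = 0$. The coefficient of $z^{-1}$ in $\rho_F$ is $[2\zeta_F - 3t\xi_F]/d$, so taking $F = E_1$ gives
\[
0 = [2W' - 3t\tau^2] = [5t^3 + 6pe - 2b] .
\]
Since $w \neq 0$ and the $t_j$ are distinct, we get $[1] \neq 0$, and the first two claims follow.

If some $m_j$ were not a multiple of the smallest one, then the least such $m_j$ would be indecomposable. This would give two nonzero proportional vectors $w$ with disjoint supports.
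\end{proof}

Divide the $m_j$ by the smallest one, and let $S = \{j : m_j = 1\}$. Then $S$ is the support of $w$. By (\ref{eq:moments}), we have $w_j = R(t_j)/W'(t_j)$, where
\[
R(t) = t^3 - et^2 - pt - 2pe - \tfrac{3}{2}\mu
\]
is the polynomial part of $W(t)(t^{-1} + 2pt^{-3} + \mu t^{-4})$. Let $D_j = t_j^2 - 4p$, which is nonzero by (\ref{eq:nodes}).

\begin{lem} \label{lem:eqs}
We have $d = \frac{9}{4}e\mu + 3pe^2 + \frac{3}{2}p^2$. Equivalently,
\begin{equation} \label{eq:Wfinal}
W(t) = t^4 - et^3 - 3pt^2 - \tfrac{5}{2}\mu t + \tfrac{1}{4}e\mu - \tfrac{3}{2}p^2 .
\end{equation}
In particular, $(p,\mu) \neq (0,0)$. Moreover,
\begin{equation} \label{eq:lin}
\sum_j \frac{D_j}{m_j}\,t_j\tau_j^2 = 0, \qquad \sum_j \frac{D_j}{m_j}\,\tau_j\big(R(t_j) - p\tau_j\big) = 0 .
\end{equation}
\end{lem}

\begin{proof}
We compute $\Lambda$ in the basis $E_1,E_0,E_{-1},E_{-2}$. Write $\xi_n,\zeta_n$ for the entries of (\ref{eq:data}), and let
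\[
\beta_{l,n} = 2f'\xi_l\xi_n - 3t(\xi_l\zeta_n + \zeta_l\xi_n) + 2\zeta_l\zeta_n .
\]
Since $(x-t)(y-t) = f'(t)$ and $x+y = -t$, we have $\beta(E_l,E_n) = -[\lambda\beta_{l,n}]/d^2$ and $E_n^* = -(E_{n+1} + eE_n)/2$. So $\Lambda_{l,n} = 2d^3\Lambda(E_l,E_n)$ equals $[H_{l,n}]$, where
\[
H_{l,n} = \frac{\tau}{W'}\Big(2d(\tau^n\xi_l - \tau^l\xi_n) - \beta_{l,n+1} + \beta_{l+1,n}\Big) .
\]
The denominators cancel by (\ref{eq:basic}), and then (\ref{eq:moments}) gives the last column below.
\[
\begin{array}{c|c|c}
(l,n) & H_{l,n} & \Lambda_{l,n} \\ \hline
(1,0) & -4d + 2(f(e)-b)\tau & -4d - 2e(f(e)-b) \\
(1,-1) & \tau(2t^2-et-4e^2-6p) & 2\mu + 4e^3 \\
(1,-2) & 3t^2-3et-6e^2-12p & -6e^2-6p \\
(0,-1) & \tau(t+2e) & 2p-2e^2 \\
(0,-2) & 2(t+2e) & 4e \\
(-1,-2) & -2 & -2
\end{array}
\]

Write $\om_4 = G\om_1$. By Lemmas \ref{lem:first}(2) and \ref{lem:real}, $G$ lies in the kernel of $\Lambda$. So the Pfaffian
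\[
\Lambda_{1,0}\Lambda_{-1,-2} - \Lambda_{1,-1}\Lambda_{0,-2} + \Lambda_{1,-2}\Lambda_{0,-1} = 4(2d - 3pe^2 - eb - 2e\mu - 3p^2)
\]
vanishes. Since $b = \frac{5}{2}\mu + 3pe$, this is the formula for $d$. We have $(p,\mu) \neq (0,0)$ because $d \neq 0$.

For $i = 0,\dots,5$, the sums $\sum_j \tau_j^i/W'(t_j)$ are $0,\,0,\,0,\,1,\,-3e,\,6e^2+3p$. Comparing with the table, we get, for $n = 1,0,-1,-2$,
\[
\Lambda_{n,-2} = -2d\sum_j \lambda_j\tau_j^n \cdot t_j\tau_j^2, \qquad \Lambda_{n,-1} + e\Lambda_{n,-2} = 2d\sum_j \lambda_j\tau_j^n \cdot \tau_j\big(R(t_j) - p\tau_j\big) .
\]
By linearity, both sums vanish when $\tau_j^n$ is replaced by $G_j$. Finally, $\lambda_jG_j$ is proportional to $\delta_jr_j^4$, and hence to $D_j/m_j$. This proves (\ref{eq:lin}).
\end{proof}

Applying Newton's identities to (\ref{eq:Wfinal}) evaluates the sums in (\ref{eq:lin}) with the $m_j$ removed. We can therefore rewrite (\ref{eq:lin}) as
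\begin{align}
\sum_{j \notin S} \Big(1 - \frac{1}{m_j}\Big)D_jt_j\tau_j^2 &= \tfrac{3}{4}\big(\mu(e^2+10p) + 22p^2e\big), \label{eq:A} \\
-p\sum_{j \notin S} \Big(1 - \frac{1}{m_j}\Big)D_j\tau_j^2 &= \tfrac{3}{2}\big(5\mu^2 + pe\mu - 8p^2e^2 - 10p^3\big), \label{eq:B}
\end{align}
where we have used that $R(t_j) = 0$ for $j \notin S$. All of these equations are homogeneous under scaling $z$, which gives $t_j,e,p,\mu$ the weights $1,1,2,3$.

\begin{lem} \label{lem:equal}
All four cylinders have the same modulus.
\end{lem}

\begin{proof}
We rule out the three smaller values of $|S|$. \\

\paragraph{\bf Case 1:} $S = \{1\}$. By (\ref{eq:moments}), we have $t_1 = 0$, and then $p = \mu = 0$. This contradicts Lemma \ref{lem:eqs}. \\

\paragraph{\bf Case 2:} $S = \{1,2\}$. Let $\sigma = t_1+t_2$ and $\sigma' = t_3+t_4$. By (\ref{eq:moments}), we have $t_1t_2 = -2p$ and $\mu = 2p\sigma$, so $p \neq 0$. Comparing the last three coefficients in (\ref{eq:Wfinal}) gives
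\[
t_3t_4 = -p - \sigma\sigma', \qquad \sigma'(\sigma^2+2p) = -6p\sigma, \qquad 3\sigma\sigma' = \sigma^2 - 7p .
\]
Hence $(\sigma^2-p)(\sigma^2+14p) = 0$. If $\sigma^2 = p$, then one of $t_1,t_2$ equals $2\sigma$, contradicting $D_j \neq 0$. Otherwise, we can scale so that $\sigma = 14$ and $p = -14$. Then
\[
e = 21, \qquad t_1,t_2 = 7 \pm \sqrt{21}, \qquad t_3,t_4 = \tfrac{1}{2}(7 \pm \sqrt{385}) .
\]
In the first equation of (\ref{eq:lin}), the terms $j = 1,2$ add up to $246960$, and the term $j = 3$ is positive. Since $-6.4 < t_4 < 0$ and $m_4 \geq 2$, the last term has absolute value less than $6.4 \cdot 97 \cdot 751/2 < 234000$. This is a contradiction. \\

\paragraph{\bf Case 3:} $S = \{1,2,3\}$. Let $k = m_4$, an integer that is at least $2$. We have $R(t_4) = W(t_4) = 0$.

Suppose that $t_4 = 0$, so that $e \neq 0$. These two equations give $\mu = -\frac{4}{3}pe$ and $p(2e^2+9p) = 0$, while (\ref{eq:A}) gives $p(13p-2e^2) = 0$. Then $p = \mu = 0$, a contradiction.

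So we can scale to get $t_4 = 1$. Let $s = e-1 \neq 0$, $M = s(1+2p)$, and $D = D_4 = 1-4p$. The equations $R(1) = W(1) = 0$ become
\begin{equation} \label{eq:curve}
\mu = -\tfrac{2}{3}(M+3p), \qquad 9p^2 = 3s - s^2 + p(9+15s-2s^2) .
\end{equation}
Substitute the first equation into (\ref{eq:A}) and (\ref{eq:B}), and simplify with the second. In each case a factor $s^2$ cancels, leaving
\begin{align*}
9(1-1/k)D &= 9 + 63p - 11M, \\
-3p(1-1/k)D &= -4 - 28p + 8p^2 + \tfrac{14}{3}M .
\end{align*}
The first of these says that $M = 9p + \ell D$, where $\ell = 9/(11k)$. The right-hand side of the second is then $(-4-2p+\frac{14}{3}\ell)D$, so
\begin{equation} \label{eq:p}
11(k-3)p = 44k - 42 .
\end{equation}
On the other hand, multiplying the second equation of (\ref{eq:curve}) by $1+2p$ and substituting $M = 9p + \ell D$ gives
\begin{equation} \label{eq:cubic}
9p(2p+1)(p-4) - 3\ell(4p-1)(p-1) + \ell^2(4p-1)^2 = 0 .
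\end{equation}

Equation (\ref{eq:p}) excludes $k = 3$. If $k = 2$, then $p = -46/11$. The first term of (\ref{eq:cubic}) is then less than $-2000$, the second is negative, and the third is less than $53$. If $k \geq 4$, then $p - 4 = 90/(11(k-3)) > 10\ell$. The first term is then greater than $90\ell p(2p+1)$, so the left-hand side is positive. In every case, (\ref{eq:cubic}) fails.
\end{proof}

\begin{proof} (of Theorem \ref{thm:E8})
Consider any cusp of an algebraically primitive Teichm\"{u}ller curve in $\Om\cM_4(6)^{\rm even}$. By Lemma \ref{lem:equal}, the right-hand sides of (\ref{eq:A}) and (\ref{eq:B}) vanish. If $p = 0$, then (\ref{eq:B}) gives $\mu = 0$, which is excluded. So we can scale to get $p = 1$. Then (\ref{eq:A}) gives
\[
\mu = -\frac{22e}{e^2+10},
\]
and (\ref{eq:B}) becomes
\[
(e^2-1)(e^4+25e^2-125) = 0 .
\]
If $e^2 = 1$, then $e\mu = -2$ and $d = 0$, which is also excluded. The change of coordinate $z \mapsto -z$ negates $e$ and $\mu$, and the stable form is determined by (\ref{eq:Wfinal}) and (\ref{eq:nodes}). Thus, up to isomorphism and scale, there are at most two possible stable forms, corresponding to
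\[
e^2 = \tfrac{1}{2}\big({-25} \pm 15\sqrt{5}\big) .
\]

Since the moduli are equal, (\ref{eq:germ}) is a line through the origin, and by Lemma \ref{lem:moments} its direction is determined by the stable form. A Teichm\"{u}ller curve is determined by its germ at a cusp. So each of the two stable forms occurs on at most one algebraically primitive Teichm\"{u}ller curve.

It remains to see that both occur on the $E_8$ curve. This curve contains a surface made of seven rectangles, one for each edge of the $E_8$ diagram, with all corners at the zero. Its horizontal and vertical cylinders correspond to the two classes of vertices in the bipartition of the diagram \cite{Lei}. In one of these directions, some cylinder has three saddle connections in each boundary. In the other, no cylinder has more than two. The two limiting stable forms are therefore distinct, so they are the two forms found above. Since every Teichm\"{u}ller curve has a cusp, the theorem follows.
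\end{proof}

\end{document}
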